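\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\LL}{\mathbb L}\newcommand{\I}{\mathbb I}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}\newcommand{\cW}{\mathcal W}
\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}\newcommand{\n}{\mathfrak n}
\newcommand{\fP}{\mathfrak P}\newcommand{\fQ}{\mathfrak Q}\newcommand{\g}{\mathfrak g}
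\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Ind}{Ind}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[Darmon points and characters of large order]{The algebraicity of Darmon points attached to ring class characters of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $2$ and $\chi$ a ring class character of order $n\geq3$ of a real quadratic field $K$. We prove that the Darmon point attached to $f$ and $\chi$ is a non-zero linear combination of global points with algebraic coefficients, provided that $L(f/K,\chi,s)$ has a simple zero at $s=1$ and $L(f/K,\chi^j,1)\neq0$ for $j\not\equiv\pm1\pmod n$. For every $K$ we then construct pairs $(f,\chi)$ with these properties and $n$ arbitrarily large. As a consequence, every ring class extension of $K$ whose degree is prime to $30$ and to its discriminant lies in a compositum of fields of definition of algebraic Darmon points.
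\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a real quadratic field and $p$ a prime inert in $K$. In \cite{Dar} Darmon constructed $K_p$-rational points on elliptic curves with multiplicative reduction at $p$, and conjectured that they are defined over ring class fields of $K$. The construction was extended to Jacobians in \cite{Das}, to quaternion algebras in \cite{Gr} and \cite{LRV}, and to an adelic setting in \cite{GMM}.

The first algebraicity theorem, for genus characters, is due to Bertolini and Darmon (\cite{BD4}). Longo and Vigni proved its quaternionic version in \cite{LV}, which is the starting point of this article; refinements can be found in \cite{LMH} and \cite{Mo2}. These results use the factorization of $L(f/K,\chi,s)$ for quadratic $\chi$, so their points are defined over abelian extensions of $\Q$. For other characters, \cite{Ast} relates one Frobenius component of the Darmon point to a Selmer class, which is not known to come from a point.

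If $\chi$ has order $n$, one may try to use Heegner points over a totally real subfield $F$ of degree $n$ of the field cut out by $\chi$. However, $L(f/F,s)$ involves all the powers of $\chi$. When $f$ and $\chi$ have coprime conductors these powers have the same root number, and for large $n$ the Heegner points are torsion. We exploit the fact that this changes when $f$ is supercuspidal of type $\chi$ at a prime where $\chi$ is totally ramified: the root numbers of $\chi^{\pm1}$ are then opposite to those of all other powers.

To state our results, let $f$ be a newform of weight $2$ and trivial character, with Hecke field $\F$, and let $A/\Q$ be an associated abelian variety with an action of $\cO_\F$. Let $\chi$ be a ring class character of $K$ of order $n\geq3$, cutting out the field $H$. Let $p\geq5$ be inert in $K$ and unramified in $H$, and suppose that $p$ divides the level of $f$ exactly. We assume that $H$ is totally real and that $a_p(f)=1$; a quadratic twist reduces the general case to this one. Set $A(H)_{\bar\Q}:=A(H)\otimes_{\cO_\F}\bar\Q$. When $L(f/K,\chi,s)$ has sign $-1$, there is a Darmon point
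\[ P_\chi\in A(K_p)^\wedge\otimes_{\cO_\F\otimes\Z_p}\bar\Q_p, \]
well defined up to $\bar\Q^\times$ (see \S\ref{darmon}); here $\wedge$ denotes $p$-adic completion. Write $\loc$ for the natural map from $A(H)_{\bar\Q}$ to this two-dimensional $\bar\Q_p$-vector space.

\begin{theorem}\label{A}
Assume that
\begin{equation}\label{hyp}
\ord_{s=1}L(f/K,\chi,s)=1,\qquad L(f/K,\chi^j,1)\neq0\quad\text{for }j\not\equiv\pm1\pmod n.
\end{equation}
\begin{enumerate}
\item As a representation of $\Gal(H/\Q)$, the space $A(H)_{\bar\Q}$ is induced from a faithful character of $\Gal(H/K)$.
\item There is a non-zero $\mathbf P_\chi\in A(H)_{\bar\Q}$ such that $P_\chi=\loc(\mathbf P_\chi)$.
\item If $n$ is odd then $\mathbf P_\chi$ is an eigenvector for $\Gal(H/K)$.
\end{enumerate}
\end{theorem}

Both Frobenius components of $P_\chi$ are covered. By (1), the field of definition of $\mathbf P_\chi$ over $K$ is exactly $H$. Our second result shows that \eqref{hyp} does occur.

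\begin{theorem}\label{B}
Let $n$ be a power of a prime $r\geq7$ that is unramified in $H$, and suppose that some prime $\ell$ inert in $K$ is totally ramified in $H/K$. For every prime $p\geq5$, $p\neq r$, that is inert in $K$ and unramified in $H$, there are infinitely many newforms $f$ as above which satisfy \eqref{hyp} and for which $\Gal(H/K)$ acts on $\mathbf P_\chi$ through $\chi$ or $\chi^{-1}$.
\end{theorem}

\begin{corollary}\label{C}
Let $K$ be any real quadratic field and let $H_0/K$ be a subextension of a ring class field, of degree prime to $30\operatorname{disc}(H_0)$. Then $H_0$ is contained in a compositum of fields of definition of algebraic Darmon points $\mathbf P_\chi$.
\end{corollary}

\begin{remark}
We do not prove Darmon's conjecture in full. Condition \eqref{hyp} forces $f$ and $\chi$ to ramify at a common prime, so the case of coprime conductors is not treated. The varieties in Theorem \ref{B} have large dimension. The coefficients of $\mathbf P_\chi$ are shown to lie in $\bar\Q$ rather than in $\F(\chi)$, and we do not distinguish $\chi$ from $\chi^{-1}$.
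\end{remark}

The method of \cite{BD4} and \cite{LV} does not suffice for Theorem \ref{A}, because the factors with $j\not\equiv\pm1$ have generic sign $-1$ in the Hida family of $f$. We proceed as follows.
\begin{enumerate}
\item Using auxiliary primes, we construct $p$-adic $L$-series over the subfields of $H$ in which the local characters above $p$ vary independently. Their leading terms contain quadratic forms $b$ attached to the primes above $p$.
\item Over $K$, the form $b$ computes the square of $P_\chi$. Over the fixed field of a reflection, it computes the square of a Heegner point (Proposition \ref{heegner}).
\item The series over $H$ factors both over $K$ and over each of these fixed fields. Comparing terms of degree $n+2$ relates the two kinds of points (Theorem \ref{factor}).
\end{enumerate}

The limit over auxiliary primes is a form of Taylor--Wiles patching, used for Euler systems in \cite{Sw}. The shape of the leading terms is suggested by \cite{MT}, \cite{Sp} and \cite{BG}, and we derive it by the method of \cite{GS} and \cite{BDJ}. Proposition \ref{heegner} adapts \cite{BD3} and \cite{Mo1}. The proof of Theorem \ref{B} uses Wan's divisibility (\cite{Wan}) together with ideas from \cite{BD2}, \cite{Ho}, \cite{Zh} and \cite{BCK}.

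\section{Darmon points and toric periods}

\subsection{Local points}

Fix an isomorphism $\mathbb C\simeq\bar\Q_p$. Let $\LL$ be a finite extension of $\Q_p$, enlarged when necessary, with ring of integers $\cO$. The ideal $p\cO_K$ splits completely in $H$, so $H_\fP=K_p$ for each of the $n$ primes $\fP|p$. Let $\loc_\fP$ be the corresponding localization maps, with $\loc=\loc_{\fP_0}$. We write $\tau$ both for the generator of $\Gal(K_p/\Q_p)$ and for the Frobenius of $\fP_0$. The latter is a reflection in the dihedral group $\Gal(H/\Q)$.

Since $a_p=1$, the variety $A$ is uniformized by a split torus. For a finite extension $k_\p$ of $\Q_p$ we get
\[ A(k_\p)^\wedge\otimes_{\cO_\F\otimes\Z_p}\LL\simeq\bigl((k_\p^\times)^\wedge\otimes\LL\bigr)/\LL\mathbf q,\qquad\mathbf q\in(\Q_p^\times)^\wedge\otimes\LL,\quad\ord_p(\mathbf q)=1. \]
The dual of this space is
\[ \cT(k_\p):=\{a\in\Hom_{\rm cont}(k_\p^\times,\LL)\mid a(\mathbf q)=0\}\simeq\Hom_{\rm cont}(\cO_\p^\times,\LL). \]
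Let $\log_{\mathbf q}$ be the branch of the logarithm that kills $\mathbf q$. Then $a_\pm:=\log_{\mathbf q}\pm\log_{\mathbf q}\circ\tau$ form a basis of $\cT(K_p)$. The next lemma is of the kind studied in \cite{BSW}.

\begin{lemma}\label{log}
If $Q\in A(H)_{\bar\Q}$ is non-zero then $\log_{\mathbf q}(\loc Q)\neq0$.
\end{lemma}

\begin{proof}
Write $Q=\sum_{i=1}^sQ_i\otimes c_i$ with the $c_i$ linearly independent over $\F$. Up to a scalar, $\log_{\mathbf q}$ is the logarithm attached to an algebraic $\F$-eigendifferential $\omega$. Suppose that it kills $Q$. By the $p$-adic analytic subgroup theorem (\cite{FP}), a multiple of $(Q_i)$ lies in an abelian subvariety $C\subset A^s_{\bar\Q}$ on which $(c_1\omega,\dots,c_s\omega)$ vanishes.

By \cite{Ri}, $\operatorname{End}(A_{\bar\Q})\otimes\Q$ is central simple over a field $\F_0\subset\F$ and has $\F$ as a maximal subfield. It acts on the rational character group of the torus, which is an $\F$-line, so it equals $\operatorname{End}_{\F_0}(\F)$. Hence, up to isogeny, $A^s=A_0\otimes_{\F_0}\F^s$ and $C=A_0\otimes_{\F_0}W$ for a subspace $W$ killed by $w\mapsto\sum c_iw_i$. Thus $W=0$ and $Q=0$.
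\end{proof}

\subsection{Hida families}\label{hida}

Let $k$ be a subfield of $H$. The base change $\pi_k$ of $f$ exists, by solvable base change to $H$ and descent. Let $\Sigma$ be a set of primes of $k$ above $p$. Let $B/k$ be a quaternion algebra, split at $\Sigma$ and at exactly $d$ real places, such that $\pi_k$ has a transfer $\pi^B$ to $G:=B^\times/k^\times$. Let $Y_U$ be the locally symmetric space of $G$ of level $U$.

We always use the part of $H^*_c(Y_U,\cdot)$ fixed by $\pi_0(G(k\otimes\mathbb R))$. As $U$ shrinks, the finite part of $\pi^B$ occurs there once, in degree $d$, and so has a $\bar\Q$-structure. A character $\nu$ of $\cO_\p^\times$ is viewed as the nebentypus $\mat xyzw\mapsto\nu(x/w)$. Put $U_\p:=\sum_{y\bmod\p}\mat py01$ and $\Lambda:=\cO[\![\prod_{\p\in\Sigma}(1+p\cO_\p)]\!]$.

\begin{proposition}\label{family}
There are a local domain $\I$, finite and torsion-free over $\Lambda$, an $\LL$-point $x_0$ of $\I$ and characters $\mu_\p:k_\p^\times\to\I^\times$ trivial at $x_0$, all independent of $B$, with the following properties.
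\begin{enumerate}
\item The point $x_0$ is smooth and $(d\mu_\p)$ identifies its tangent space with $\bigoplus_{\p\in\Sigma}\cT(k_\p)$.
\item Every $\phi\in\pi^B$ that is new at $\Sigma$ is the specialization at $x_0$ of an $\I[1/p]$-adic Hecke eigenclass $\Phi$ of nebentypus $(\mu_\p)$ with $U_\p\Phi=\mu_\p(p)\Phi$.
\item For $x=x_0$ and for a Zariski dense set of points $x$, called classical, $\Phi_x$ belongs to a cuspidal representation $\pi_x$ of parallel weight $2$. Its component at $\p\in\Sigma$ has Kirillov function $\mu_{\p,x}(t)|t|\mathbf 1_{\cO_\p}(t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Outside $\Sigma$, use the new level where $B$ splits and a primitive idempotent of $\pi^B_v$ where it does not. (We pass to a neat subgroup and apply idempotents after inverting $p$.) The $\Sigma$-ordinary cohomology is computed by a perfect complex of $\Lambda$-modules, compatibly with specialization; see \cite{Hi} and \cite[\S6]{KT}, where the argument is local at each prime. After localizing at the eigenvalues of $\pi_k$, its fibre at the trivial character is a line in degree $d$. Therefore the completed localizations of the cohomology and of the Hecke algebra are free of rank one over that of $\Lambda$.

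Let $\I$ be the unique irreducible component through this point. Clearing denominators gives $\Phi$ for the new vector, and linear combinations of translates give (2). The points above characters of finite order are dense and carry classical eigenclasses. Their Galois representations glue to a pseudo-character which is irreducible at $x_0$, hence on a dense open set. There the classes are cuspidal, and the nebentypus and the $U_\p$-eigenvalue determine the Kirillov function. This proves (3). The Jacquet--Langlands correspondence and the uniqueness of the component show that $\I$ is independent of $B$.

At classical points, the local Galois representation at $\p$ is an extension of $\mu_\p$ by $\mu_\p^{-1}(1)$. By density the same holds over the completed local ring at $x_0$. The extension class at $x_0$ is $\mathbf q$, so local duality gives $d\mu_\p(\mathbf q)=0$, as in \cite{GS}. This proves (1).
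\end{proof}

We use formal coordinates $x\in\bigoplus\cT(k_\p)$ centred at $x_0$, so that $\log\mu_\p=x_\p+O(x^2)$. Away from $p$, inertial types and monodromy are constant near $x_0$, since the local components of $\pi_\Q$ are generic. Hence base change maps the family over $\Q$ to the family over $K$. On tangent spaces this map is $x\mapsto x\circ\N$.

\subsection{Toric periods}

Let $k'\subset B$ be an \'etale quadratic $k$-algebra, unramified at $\Sigma$ and split at the same real places as $B$. Set $T:=k'^\times/k^\times$. All characters of $T(\A_k)/T(k)$ will be trivial at infinity. Let $S$ be a finite set of places, containing those above $p\infty$, outside which the data are unramified.

At $\Sigma$ and outside $S$, choose coordinates in which $\cO_{k',v}\subset\mathrm M_2(\cO_v)$ and $T_v$ is diagonal if it is split. At inert primes of $\Sigma$ we ask that $\mat{-1}001$ invert $T_\p$. Let $T_m\subset T_\p$ be the image of $1+p^m\cO_{k',\p}$. For a finite set $Q$ of split primes outside $S$ put
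\[ g_m:=\prod_{\p\in\Sigma\text{ split}}\mat{p^m}101_\p\ \prod_{\p\in\Sigma\text{ inert}}\mat{p^m}001_\p\ \prod_{v\in Q}\mat1{\varpi_v^{-1}}01_v. \]
Let $\psi$ be a character with values in an $\I$-algebra of finite cardinality, tame at $Q$ and unramified outside $S\cup Q$. After multiplying $\Phi$ by a fixed power of $p$, define for large $m$
\[ \theta_Q(\Phi,\psi):=\prod_{\p\in\Sigma}\mu_\p(p)^{-m}\int\psi\cdot g_m\Phi. \]
The integral is over the $d$-dimensional locally symmetric space of $T$ whose level is $T_m$ at $\Sigma$, $1+\varpi_v\cO_v$ at $Q$, fixed and small at $S-\Sigma$, and maximal elsewhere. The $U_\p$-relation makes the value independent of $m$. We obtain a measure with values in $\I[1/p]$, whose denominator is independent of $Q$.

\begin{lemma}\label{vanish}
\begin{enumerate}
\item Let $j\in G(k)$ invert $T$ and let $\Phi'$ be the translate of $\Phi$ by the components of $j$ at the finite places of $S-\Sigma$. Then $\theta_Q(\Phi,\psi)=\pm\psi(t)\theta_Q(\Phi',\psi^{-1})$ for some $t\in T(\A_k)$ independent of $\psi$.
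\item If $T$ is split at $\p\in\Sigma$ and $\psi_\p=\mu_\p^{\pm1}$ then $\theta_Q(\Phi,\psi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), substitute $t\mapsto t^{-1}$ in the integral. At each finite place outside $S-\Sigma$, the element $jg_m$ lies in $T_vg_m$ times the stabilizer of $\Phi$. At the split primes of $\Sigma$, and similarly at $Q$, this follows from $\mat0110\mat{p^m}101=\mat{p^m}101\mat{-1}0{p^m}1$.

By (1), in (2) we may assume that $\psi_\p\mu_\p=1$. Then $\psi\Phi$ has constant coefficients on the space of $T$ of level $\cO_\p^\times$ at $\p$. Let $J$ be its integral there, with the other components of $g_m$ kept in place. Pushing forward to this level replaces $\mat{p^m}101$ by
\[ \sum_{y\in(\cO_\p/p^m)^\times}\mat{p^m}y01=U_\p^m-\mat p001U_\p^{m-1}. \]
Hence $\theta_Q(\Phi,\psi)$ is a multiple of $\bigl(1-\psi_\p\mu_\p(p)^{-1}\bigr)J=0$.
\end{proof}

For a character $\xi$ of an unramified \'etale $\Q_p$-algebra, let $\g(\xi):=\int\xi(z)\mathbf e(\operatorname{Tr}z)\,dz$ be Tate's gamma integral. Here $\mathbf e$ is the standard additive character and the integers have volume $1$. On a field with residue cardinality $\N\p$, an unramified $\xi$ has
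\begin{equation}\label{gamma}
\g(\xi)=\bigl(1-\xi(p)^{-1}\bigr)\big/\bigl(1-\xi(p)/\N\p\bigr).
\end{equation}
For $v\in Q$, let $e_v(\xi)$ be the zeta integral of the translate by $g_m$ of the spherical Whittaker function, divided by the local $L$-factor, with $1+\varpi_v\cO_v$ of volume $1$. The Hecke relation gives $e_v(1)=a_v-2$. Write $L^\Sigma$ for central values without the Euler factors at $\Sigma$.

\begin{lemma}\label{interp}
Let $x$ be classical and let $\psi$ have finite order.
\begin{enumerate}
\item If $k'=k\times k$ then
\[ \theta_Q(\Phi_x,\psi)=Z\cdot L^\Sigma(\pi_x\otimes\psi)\prod_{\p\in\Sigma}\g(\mu_{\p,x}\psi_\p)\prod_{v\in Q}e_v(\psi_v), \]
where $Z$ is the normalized zeta integral at $S-\Sigma$.
\item If $k'$ is a field and $\Sigma=\{\p\}$ then, for any two families $\Phi,\Phi'$,
\[ \theta_Q(\Phi_x,\psi)\theta_Q(\Phi'_x,\psi^{-1})=c_x\,c_T\,u\,Z'\cdot L^\Sigma(\pi_{x,k'}\otimes\psi)\,\g\bigl((\mu_{\p,x}\circ\N)\psi_\p\bigr)\prod_{v\in Q}e_v(\psi_v)e_v(\psi_v^{-1}). \]
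Here $Z'$ is the normalized toric integral at $S-\Sigma$, the constant $c_x\neq0$ is independent of $T,Q,\psi$, the constant $c_T>0$ is algebraic and independent of $x,Q,\psi$, and $u$ is a product of values of $\mu_{\p,x}$ and $\psi_\p$ at fixed units.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Hecke's integral, with the Kirillov function of Proposition \ref{family}. Part (2) is Waldspurger's formula (\cite[Theorem 1.4]{YZZ}). At $v\in Q$ the toric integral is a product of two zeta integrals.

At $\p$, put $\mu:=\mu_{\p,x}$ and realize $\pi_{x,\p}$ as a quotient of the space of functions $h$ on $k'_\p-\{0\}$ with $h(cz)=\mu(c)^2h(z)$ for $c\in k_\p^\times$. The invariant pairing has kernel $(\mu|\cdot|)^{-2}(\det(z,z'))$, understood by analytic continuation. Our vector is supported on one orbit of $T_m$. Put $\Xi:=(\mu\circ\N)\psi_\p$. Up to the stated factors, the toric integral divided by $\operatorname{vol}(T_m)^2$ is therefore
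\[ \int_{T_\p}\Xi(z)\,|\N z|\,(\mu|\cdot|)^{-2}(\operatorname{Tr}z)\,d^\times z. \]
Integrating first along $k_\p$-lines in the definition of $\g(\Xi)$ shows that this equals $\g(\Xi)/\g(\mu^2|\cdot|)$. The denominator is absorbed in $c_x$.
\end{proof}

\subsection{Darmon points}\label{darmon}

Suppose that $\Sigma=\{\p\}$ with $\p$ inert in $k'$, and let $X:=\cO_{k',\p}^\times$ be the set of primitive vectors in $\cO_{k',\p}\simeq\cO_\p^2$. Let $Y$ be the space of level $\mathrm{PGL}_2(\cO_\p)$ at $\p$. The classes $\mu_\p(p)^{-m}\mat{p^m}001\Phi$ are compatible under traces. By Shapiro's lemma they define $\tilde\Phi\in H^d_c(Y,I^\vee)$, where $I$ is the module of continuous functions $h$ on $X$ with $h(cz)=\mu_\p(c)^2h(z)$ for $c\in\cO_\p^\times$.

Since $\pi_k$ is new at $\p$, the localization of $H_c^*(Y,\LL)$ at its Hecke eigenvalues is zero. Thus $\tilde\Phi_{x_0}$ takes values in the dual of $\mathrm{St}:=C(\mathbb P^1(k_\p),\LL)/\LL$; it is the usual measure-valued class of $\phi$. Let $\cW$ be the space of continuous $w:X\to\LL$ such that $w(cz)-w(z)$ is independent of $z$ for every $c$, modulo constants. The action on $\cW/\mathrm{St}$ is trivial, so $\tilde\Phi_{x_0}$ lifts to a unique eigenclass $\tilde\phi\in H_c^d(Y,\cW^\vee)$. Each $a\in\cT(k'_\p)$ restricts to a $T_\p$-invariant element of $\cW$.

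\begin{definition}\label{defP}
For $\xi$ of finite order with $\xi_\p=1$, the point $P(\phi,\xi)\in A(k'_\p)^\wedge\otimes\LL$ is defined by
\[ a\bigl(P(\phi,\xi)\bigr)=\int\xi\cdot\tilde\phi(a)\qquad\text{for all }a\in\cT(k'_\p), \]
the integral being over the space of $T$ of maximal level at $\p$.
\end{definition}

Take $k=\Q$ and $k'=K$. Let $B$ ramify at the primes $v\neq p$ where the Tunnell--Saito sign of $(f,\chi)$ is $-1$. Let $\phi$ be a $\bar\Q$-rational vector on which the local toric functionals away from $p$ do not vanish. The \emph{Darmon point} is $P_\chi:=P(\phi,\chi)$. By local multiplicity one it is well defined up to $\bar\Q^\times$. Definition \ref{defP} is the integral formula of \cite[Theorem 1.2]{LV}. It agrees with the constructions quoted in the introduction, because the cochain used there to integrate divisors of non-zero degree provides a lift to $\cW^\vee$.

If $B$ is totally definite, the theorem of \v Cerednik and Drinfeld identifies $\phi$ with a parametrization of $A$ by a Shimura curve whose algebra ramifies at $\p$. This identification respects $\F$-structures, and $P(\phi,\xi)$ is the localization of the corresponding Heegner point (\cite{BD1}, \cite{Mo1}, \cite{BG}).

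\section{Explicit formulas for Darmon points}

\subsection{Auxiliary primes}

Take for $S$ the places above a finite set of rational places, so large that all subfields of $H$ have trivial $S$-class group.

\begin{lemma}\label{aux}
There are sets $Q_m=\{v_{m,1},\dots,v_{m,h}\}$ of primes outside $S$, split completely in $H(\boldsymbol\mu_{p^m})$, with the following properties.
\begin{enumerate}
\item For each $i$, the sequence $a_{v_{m,i}}(f)$ has a $p$-adic limit different from $2$.
\item Let $k\subset H$ and let $\lambda_p:(k\otimes\Q_p)^\times\to\Z_p$ be a continuous homomorphism. Then $\lambda_p\bmod p^m$ extends to a homomorphism $\lambda_m:\A_k^\times/k^\times\to\Z/p^m$ that is trivial at the other places of $S$ and unramified outside $p$ and $Q_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $H$ is totally real, $\cO_{H,S}^\times\otimes\F_p$ injects into $H_\infty^\times\otimes\F_p$, where $H_\infty:=H(\boldsymbol\mu_{p^\infty})$. Choose $\sigma_1,\dots,\sigma_h\in G_{H_\infty}$ generating the Galois group of the corresponding Kummer extension. The form $f$ has no CM, so open subgroups of $G_{H_\infty}$ have Zariski dense image in $\mathrm{SL}_2$. Hence we may assume that no $\sigma_i$ has trace $2$. Choose $v_{m,i}$ with Frobenius tending to $\sigma_i$.

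The map $\cO_{k,S}^\times\otimes\Z/p^m\to\bigoplus_{v|Q_m}\F_v^\times\otimes\Z/p^m$ of free $\Z/p^m$-modules is injective modulo $p$, so it is split injective. We can therefore cancel $\lambda_p$ on $\cO_{k,S}^\times$ by a character of $\prod_{v|Q_m}\cO_v^\times$. Since the $S$-class group is trivial, this defines $\lambda_m$.
\end{proof}

Let $\cX_k$ be the $\Z_p$-module of all sequences $\lambda=(\lambda_m)$ as in (2), for varying $\lambda_p$. The local components $\lambda_\p$, $\p|p$, can be prescribed arbitrarily. Composition with the norm maps $\cX_k$ to $\cX_H$. If $\lambda\in\cX_K$ then $\lambda-\lambda\circ\tau$ is trivial on $\A_\Q^\times$; we call such elements anticyclotomic.

Fix a non-principal ultrafilter on the positive integers. Let $\lambda^{(1)},\dots,\lambda^{(g)}$ be sequences as above that are characters of $T$ and are unramified at the $p$-adic primes outside $\Sigma$. Let $\xi$ be a character of finite order that is trivial at all the primes above the $Q_m$. Divide the measure $\xi\theta_{Q_m}$ by the product of the numbers $a_v(f)-2$ over the primes $v$ of $k$ above $Q_m$, and push it forward to $(\Z/p^m)^g$. The denominators are bounded, so by compactness there is a limit along the ultrafilter in $\I[\![\Z_p^g]\!][1/p]$. Complete at $x_0$ and send the $i$-th generator of $\Z_p^g$ to $\exp(z_i)$. We get a power series
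\[ \Theta(x,\lambda)\in\LL[\![x,z_1,\dots,z_g]\!],\qquad\lambda=\textstyle\sum z_i\lambda^{(i)}. \]
The construction commutes with products and with $\Z_p$-linear substitutions. We may thus enlarge the list freely and regard the $\lambda_\p$ as part of a system of coordinates.

\subsection{The first derivative}

\begin{proposition}\label{deriv}
In the setting of Definition \ref{defP},
\[ \Theta(x,\lambda)=(x\circ\N-\lambda_\p)\bigl(P(\phi,\xi)\bigr)+\text{terms of degree at least }2. \]
\end{proposition}

\begin{proof}
The sums over $T_\p/T_m$ in $\theta_Q(\Phi,\psi)$ are Riemann sums. Up to values of $\psi$ and $\mu_\p$ at fixed elements, they compute $\int\psi\cdot\tilde\Phi(h)$, where $h=(\mu_\p\circ\N)\psi_\p^{-1}$ and $\tilde\Phi$ is translated at $Q$. Work over the dual numbers, with $\mu_\p=1+\epsilon x$ and $\psi=\xi(1+\epsilon\lambda)$. Then $h=1+\epsilon a$ with $a:=x\circ\N-\lambda_\p$.

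This function lies in the submodule $I'\subset I$ of functions $s+\epsilon w$ with $s$ constant. The module $I'$ has a filtration with graded pieces $\LL$, $\mathrm{St}$, $\LL$. After localizing at $\pi_k$, a class with values in its dual is therefore determined by the induced class for $\mathrm{St}$. It follows that $\tilde\Phi|_{I'}$ is the pull-back of $\epsilon\tilde\phi$ under the map $I'\to\cW$, $s+\epsilon w\mapsto w$.

This equality holds integrally after multiplication by a fixed power of $p$, so we can reduce it modulo $p^m$. It gives $\psi\tilde\Phi(h)=\epsilon\,\xi\tilde\phi(a)$. Each auxiliary prime now contributes the factor $a_v-2$, which has been divided out.
\end{proof}

\section{Special values of $L$-functions}

\subsection{$p$-adic $L$-series}

Let $k'=k\times k$ and let $\xi$ be a character of $\Gal(H/k)$. Choose $\phi$ new above $p$ with non-zero zeta integrals at $S$. Write $\cL_{k,\xi,\Sigma}(x,\lambda)$ for the resulting series $\Theta$, scaled so that at $x=0$ it is the limit of the measures
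\begin{equation}\label{values}
\psi\longmapsto L^\Sigma(f/k,\xi\psi,1)\prod_{\p\in\Sigma}\g(\xi_\p\psi_\p)\prod_{v|Q_m}\frac{e_v(\psi_v)}{e_v(1)}.
\end{equation}
We abbreviate $\cL(0,\lambda)$ to $\cL(\lambda)$. Decompose
\[ \lambda_\p=\lambda_\p^0+y_\p\ord_p,\qquad\lambda_\p^0\in\cT(k_\p),\quad y_\p:=\lambda_\p(\mathbf q). \]
By \eqref{gamma}, on the subspace $\lambda^0_\p=0$ we have
\begin{equation}\label{remove}
\cL_{k,\xi,\Sigma}(\lambda)=\bigl(1-\xi_\p(p)^{-1}\exp(-y_\p)\bigr)\cL_{k,\xi,\Sigma-\{\p\}}(\lambda).
\end{equation}
Suppose that $H/k$ is abelian, and let $\Sigma_H$ be the set of primes above $\Sigma$. The auxiliary primes split completely and $\g$ satisfies the Davenport--Hasse relation, so \eqref{values} gives
\begin{equation}\label{artin}
\cL_{H,1,\Sigma_H}(\lambda\circ\N)=\prod_\xi\cL_{k,\xi,\Sigma}(\lambda).
\end{equation}

Lemma \ref{interp}(1) also gives a period $\Omega_k\in\mathbb C^\times$ such that $L(f/k,\psi,1)\in\bar\Q\,\Omega_k$ for all totally even $\psi$ of finite order. If \eqref{artin} is not identically zero, then some value $L(f/H,\psi\circ\N,1)$ is non-zero, and so
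\begin{equation}\label{periods}
\Omega_H\in\bar\Q^\times\,\Omega_k^{[H:k]}.
\end{equation}

\begin{proposition}\label{shape}
Let $\p\in\Sigma$ satisfy $\xi_\p=1$, and put $\cL:=\cL_{k,\xi,\Sigma}$.
\begin{enumerate}
\item Every monomial of $\cL(\lambda)$ is divisible by $y_\p$ or has degree at least $2$ in $\lambda_\p^0$.
\item If $\Sigma=\{\p\}$, the linear term of $\cL(x,\lambda)$ is $y_\p L(f/k,\xi,1)$.
\item If moreover $L(f/k,\xi,1)=0$, there is a quadratic form $b=b_{k,\xi,\p}$ on $\cT(k_\p)$ such that the quadratic term of $\cL(\lambda)$ is congruent to $b(\lambda_\p^0)$ modulo $y_\p$, and the quadratic term of $\cL(x,0)$ is $-b(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{vanish}(2) to the finite quotients of $\I[\![\Z_p^g]\!]$. It shows that $\cL(x,\lambda)$ vanishes when $\lambda_\p=\pm\log\mu_\p(x)$, for all values of the other coordinates. Differentiate these two identities at $x=0$ in a direction $a\in\cT(k_\p)$. Along $x=\lambda_\p=0$ we get $\cL=0$ and $\partial_x\cL(a)\pm\partial_{\lambda_\p}\cL(a)=0$, so both derivatives vanish. This proves (1) and, together with \eqref{remove}, also (2).

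In (3), the form $b$ exists by (1). Let $\cL_2$ be the quadratic term of $\cL$. The linear term is zero, so $\cL_2(x,\lambda)=\cL_2(x,-\lambda)=0$ whenever $\lambda_\p=x$. Adding the two equations gives $\cL_2(x,0)+b(x)=0$.
\end{proof}

\subsection{Heegner points}\label{heegsec}

Until the end of Section \ref{alg} we assume \eqref{hyp}. Put $V:=A(H)\otimes_{\cO_\F}(\bar\Q\cap\mathbb R)$.

Let $\sigma\in\Gal(H/\Q)$ be a reflection, $F:=H^\sigma$, and $\varepsilon$ the non-trivial character of $\Gal(H/F)$. Both $\Ind_F^\Q1$ and $\Ind_F^\Q\varepsilon$ contain $\Ind_K^\Q\chi$, and $L(f/H,s)$ has a double zero. So $L(f/F,s)$ and $L(f/F,\varepsilon,s)$ have simple zeros.

We use the Gross--Zagier--Kolyvagin theorem over totally real fields (\cite{YZZ}, \cite{Ne}): for $A$ and its quadratic twists, analytic rank $0$ or $1$ equals the rank over $\cO_\F$. It shows that $V$ is a plane on which $\sigma$ has eigenvalues $\pm1$. Let $Q_\sigma^1$ and $Q_\sigma^\varepsilon$ be corresponding eigenvectors. The same theorem shows that $A(H')$ is finite for $K\subset H'\subsetneq H$. This proves part (1) of Theorem \ref{A}.

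\begin{proposition}\label{heegner}
Let $\p|p$ be a prime of $F$ of degree two, and identify $F_\p$ with $H_\fP=K_p$ for some $\fP|\p$. For $\eta\in\{1,\varepsilon\}$ there is a positive real number $c\in\bar\Q\,\Omega_F$ such that
\[ b_{F,\eta,\p}(a)=-c\cdot a(\loc_\fP Q_\sigma^\eta)^2. \]
\end{proposition}

\begin{proof}
Consider CM extensions $M/F$, with character $\varepsilon_M$, that are inert at $\p$, inert at one further prime $\p'|p$ if $n$ is odd, and split at the other finite places of $S$. The sign of $L(f/M,\eta\circ\N,s)$ is $-1$. By \cite[Theorem B]{FH} we can choose $M$ with $L(f/F,\eta\varepsilon_M,1)\neq0$. Let $S'$ be the union of $S$ with the primes ramified in $M$.

Quadratic characters $\eta'$ that agree with $\eta$ on $S'-\{\p\}$ and are unramified and non-trivial at $\p$ give the sign $+1$. Choose one with $L(f/F,\eta',1)\neq0$. This value is positive by \cite{Guo}. Let $M'$ be the CM extension with character $\eta\eta'\varepsilon_M$. It is split at $\p$ and has the same completions as $M$ on $S'-\{\p\}$.

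Let $B$ be totally definite, with $\p'$ as its only finite ramified prime if $n$ is odd and with none if $n$ is even. Choose a real algebraic test vector $\phi$ for $(M,\eta\circ\N)$ and a family $\Phi$ through it. Let $\theta(x)$ be the period of $\Phi$ for $(M,\eta\circ\N)$, with $Q=\emptyset$. After conjugating the local tori, $\Phi$ also has a period $\theta'(x)$ for $(M',\eta'\circ\N)$, with the same factor $Z'$ on $S'-\{\p\}$. At the remaining ramified primes of $M'$ the character is unramified, and the normalized spherical integral is a positive algebraic constant independent of $x$. By Lemma \ref{interp}, the real algebraic number $\theta'(0)$ is non-zero.

The formulas for $\theta^2$ and $\theta'^2$ share the factor $L^\Sigma(\pi_x\otimes\eta\varepsilon_M)$. Comparing them with Lemma \ref{interp}(1), and using the density of classical points, we find
\[ \theta(x)^2\,\cL'(x)=c_0\,u(x)\,\theta'(x)^2\,\cL_{F,\eta,\{\p\}}(x,0). \]
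Here $c_0>0$ is algebraic, $u(0)=1$, and $\cL'$ is the split period for $\eta'$ with $Q=\emptyset$, normalized as in \eqref{values}. The factor $u$ includes the contribution of the auxiliary primes. By \eqref{gamma}, $\cL'(0)=2L(f/F,\eta',1)$.

By the Gross--Zagier formula (\cite[Theorem 1.2]{YZZ}), the Heegner point attached to $\phi$ is non-zero. It is a real algebraic multiple of $Q_\sigma^\eta$, because the twist of $A$ by $\eta\varepsilon_M$ has rank $0$. By Proposition \ref{deriv}, the linear term of $\theta$ is thus a non-zero real algebraic multiple of $x(\loc_\fP Q_\sigma^\eta)$. Now take quadratic terms and use Proposition \ref{shape}(3).
\end{proof}

\subsection{Factorization formulas}

Let $\cL_H$ be the series for $k=H$, $\xi=1$ and all $n$ primes above $p$. By Proposition \ref{shape}(1), its term of degree $n+2$ at $x=0$ has the form
\begin{equation}\label{degree}
\sum_{\{\fP,\fQ\}}b_{\fP\fQ}(\lambda_\fP^0,\lambda_\fQ^0)\prod_{\mathfrak R\neq\fP,\fQ}y_{\mathfrak R}\ +\ \bigl(\text{terms of degree}\geq n-1\text{ in the }y_{\mathfrak R}\bigr).
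\end{equation}
The sum is over pairs of distinct primes, and $b_{\fP\fQ}$ has bidegree $(2,2)$ on $\cT(K_p)^2$. By \eqref{remove}, the same $b_{\fP\fQ}$ occurs in the analogous expansion for any $\Sigma\supset\{\fP,\fQ\}$. Since \eqref{values} is Galois invariant, we have $b_{\gamma\fP,\gamma\fQ}=b_{\fP\fQ}$ for $\gamma\in\Gal(H/K)$, and
\begin{equation}\label{sym}
b_{\sigma\fP,\sigma\fQ}(a\circ\tau,a'\circ\tau)=b_{\fP\fQ}(a,a')
\end{equation}
for reflections $\sigma$. Likewise $b_\chi:=b_{K,\chi,p}$ satisfies $b_{\chi^{-1}}(a)=b_\chi(a\circ\tau)$.

\begin{theorem}\label{factor}
Let $a\in\cT(K_p)$.
\begin{enumerate}
\item $\displaystyle b_\chi(a)\,b_\chi(a\circ\tau)\prod_{j\not\equiv\pm1}L(f/K,\chi^j,1)=\sum_{\{\fP,\fQ\}}b_{\fP\fQ}(a,a)$.
\item Let $\sigma$ be the reflection exchanging $\fP$ and $\fQ$. There is a positive $c_{\fP\fQ}\in\bar\Q\,\Omega_H$ such that
\[ b_{\fP\fQ}(a,a\circ\tau)=c_{\fP\fQ}\cdot a(\loc_\fP Q_\sigma^1)^2\,a(\loc_\fP Q_\sigma^\varepsilon)^2. \]
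\end{enumerate}
\end{theorem}

\begin{proof}
Apply \eqref{artin} with $k=K$. All $y_\fP$ become equal to one variable $y$, and all $\lambda_\fP^0$ to $a$. On the right, $n-2$ factors begin with $yL(f/K,\chi^j,1)$ and the other two begin in degree $2$. Comparing terms of degree $n+2$ modulo $y^{n-1}$ with \eqref{degree} gives (1).

Now apply \eqref{artin} with $k=F=H^\sigma$ and $\Sigma=\{\p\}$, where $\p$ lies below $\fP$ and $\fQ$. If $\lambda_\p=a$ then $\lambda\circ\N$ has components $a$ and $a\circ\tau$. In degree $4$ we get
\[ b_{\fP\fQ}(a,a\circ\tau)=b_{F,1,\p}(a)\,b_{F,\varepsilon,\p}(a). \]
By Proposition \ref{heegner} and Lemma \ref{log} this is not identically zero. So \eqref{periods} applies, and (2) follows.
\end{proof}

\section{Algebraicity results for Darmon points}\label{alg}

Fix a Galois invariant inner product on $V$ and an orthonormal basis $e_\pm$ with $\tau e_\pm=\pm e_\pm$. By Lemma \ref{log} we can rescale $a_\pm$ so that they form the basis dual to $\loc(e_\pm)$. Part (2) of Theorem \ref{A} follows from the next statement.

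\begin{theorem}\label{main}
The numbers $a_+(P_\chi)$ and $a_-(P_\chi)$ lie in $\bar\Q^\times$.
\end{theorem}

\begin{proof}
Let $a=a_\pm$. Then $b_{\fP\fQ}(a,a)=b_{\fP\fQ}(a,a\circ\tau)$. Each $\loc_\fP$ is the composite of $\loc$ with an element of $\Gal(H/K)$. By Theorem \ref{factor}(2), every $b_{\fP\fQ}(a,a)$ is therefore a non-negative element of $\bar\Q\,\Omega_H$. It is positive for $\fP=\fP_0$ and $\fQ=\sigma\fP_0$ if $\sigma$ does not commute with $\tau$, since the eigenvectors of $\sigma$ then lie on neither axis. Theorem \ref{factor}(1) and \eqref{periods} for $k=K$ now give
\begin{equation}\label{balg}
b_\chi(a_\pm)\in\bar\Q^\times\,\Omega_K.
\end{equation}

Let $\Theta(x,\lambda)$ be the series attached to the data defining $P_\chi$, with $\lambda$ anticyclotomic. Then $\lambda_p$ ranges over the multiples of $a_-$, and $x\circ\N$ over those of $a_+$. Let $\cL(x,\lambda)$ be the restriction of $\cL_{K,\chi,\{p\}}$ to the base change family. Combine Lemma \ref{interp} with Lemma \ref{vanish}(1). The characters have fixed components at $S-\{p\}$, so at each classical point we get
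\[ \Theta(x,\lambda)^2=C_x\,u(\lambda)\,\cL(x,\lambda), \]
unless $\cL(x,\cdot)=0$. Here $u$ is the exponential of a linear form independent of $x$. The constant $C_x$ is the same at all finite levels $m$.

At $x_0$ the constant $C$ is non-zero, by the choice of test vectors. By \eqref{balg} we have $\cL(0,\lambda)\neq0$, so some character of finite order gives a non-zero value at a finite level. Since toric periods of $\phi$ are algebraic, $C\in\bar\Q^\times\Omega_K^{-1}$. Propositions \ref{deriv} and \ref{shape} yield
\begin{equation}\label{minus}
a_-(P_\chi)^2=C\,b_\chi(a_-).
\end{equation}
By the density of classical points,
\[ \Theta(x,0)^2\,u(\lambda)\,\cL(x,\lambda)=\Theta(x,\lambda)^2\,\cL(x,0). \]
The terms of bidegree $(2,2)$ in $(x,\lambda)$ give $a_+(P_\chi)^2b_\chi(a_-)=-a_-(P_\chi)^2b_\chi(a_+)$. Hence
\begin{equation}\label{plus}
a_+(P_\chi)^2=-C\,b_\chi(a_+).
\end{equation}
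The theorem follows from \eqref{balg}, \eqref{minus} and \eqref{plus}.
\end{proof}

\begin{proof}[Proof of part (3) of Theorem \ref{A}]
Let $n$ be odd and write $a=sa_++ta_-$. Let $\sigma\neq\tau$ be a reflection and put $\fQ:=\sigma\fP_0$ and $\beta:=b_{\fP_0\fQ}$. Let $\varphi$ be the angle of the rotation $\sigma\tau$ of $V$, so that $\sin\varphi\neq0$. Theorem \ref{factor}(2) reads
\begin{equation}\label{anti}
\beta(a,a\circ\tau)=c\bigl((t^2-s^2)\sin\varphi+2st\cos\varphi\bigr)^2,\qquad c>0.
\end{equation}

Let $F:=H^\tau$ and let $\p_0,\p$ lie below $\fP_0,\fQ$. Apply \eqref{artin} with $\Sigma=\{\p_0,\p\}$, $\lambda_{\p_0}\circ\N=za_+$ and $\lambda_\p=a+y\ord_p$. Modulo $y^2$, the term of degree $5$ on the left is $2z^2y\,\beta(a_+,a)$, by \eqref{sym}. On the right, use Proposition \ref{shape} and \eqref{remove}. The factor for $\xi=1$ begins with a multiple of $z^2y$. The factor for $\xi=\varepsilon$ begins in degree $2$, with $2b_{F,\varepsilon,\p}(a)$ modulo $y$. So $\beta(a_+,a)$ is a constant multiple of
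\[ a(\loc_\fQ e_-)^2=(s\sin\varphi\pm t\cos\varphi)^2. \]
Taking $a=a_+$ in \eqref{anti} shows that the constant is $c$. By \eqref{sym} for $\sigma$, we get $\beta(a_-,a_+)=\beta(a_+,a_-)=c\cos^2\varphi$.

The part of $\beta(a,a)+\beta(a,a\circ\tau)$ that is even in $t$ is therefore
\[ 2c\bigl((s^4+t^4)\sin^2\varphi+2s^2t^2\cos^2\varphi\bigr). \]
Subtracting \eqref{anti}, we see that the even part of $\beta(a,a)$ is $c(s^2+t^2)^2\sin^2\varphi$. By Theorem \ref{factor}(1), the even polynomial $b_\chi(a)b_\chi(a\circ\tau)$ is a non-zero multiple of $(s^2+t^2)^2$. Lemma \ref{vanish}(1) shows that $b_\chi$ and $b_{\chi^{-1}}$ are proportional, so $b_\chi$ is a multiple of $s^2+t^2$. By \eqref{minus} and \eqref{plus}, $\mathbf P_\chi$ is a multiple of $e_+\pm ie_-$, which is an eigenvector for rotations.
\end{proof}

\section{Newforms of minimal analytic rank}

\subsection{A converse theorem}\label{conv}

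Let $F$ be a totally real field, $r\geq7$ a prime unramified in $F$, $E/F$ a modular elliptic curve of conductor $\n$, and $M/F$ a CM extension. Put $W:=E[r]$ and assume the following.
\begin{itemize}
\item The map $G_F\to\operatorname{Aut}(W)$ is onto. At each $v|r$ the curve has good ordinary reduction and $a_v^2\not\equiv1\pmod r$.
\item At each $v|\n$, either $E$ is multiplicative and $W$ is ramified, or $E$ is a quadratic twist of a curve with good reduction.
\item The extension $M/F$ is ramified at some finite prime and unramified at $\n$. It is split at the additive primes and above $r\operatorname{disc}(F)$. The number of inert primes dividing $\n$ has the parity of $[F:\Q]$.
\end{itemize}

A prime $\q\nmid r\n$ of $F$ is \emph{$m$-admissible} if it is inert in $M$, $\N\q\not\equiv\pm1\pmod r$ and $a_\q\equiv\pm(\N\q+1)\pmod{r^m}$. Then $H^1(M_\q,E[r^m])=H^1_{\rm f}\oplus H^1_{\rm s}$ is a hyperbolic plane over $R:=\Z/r^m$, with $H^1_{\rm f}$ the unramified line. For a finite set $\cS$ of such primes, define $\Sel_\cS$ by the condition $H^1_{\rm s}$ at $\cS$, the ordinary condition at $r$ and the unramified condition elsewhere. Our assumptions make these conditions self-dual and compatible with passing to $r$-torsion.

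We use two standard facts (\cite{BD2}, \cite{Ho}). First, a non-zero class in $H^1(M,W)$ is non-zero at infinitely many $m$-admissible primes. Second, adding a prime $\q$ to $\cS$ or removing it lowers $\dim\Sel_\cS(M,W)$ by one if some class is non-zero at $\q$, and raises it by one otherwise.

Let $\Gamma$ be the Galois group of the anticyclotomic $\Z_r$-power extension of $M$ attached to a prime above $r$. Put $\Lambda^-:=\Z_r[\![\Gamma]\!]$ and let $\vartheta\in\Lambda^-$ be the theta element of a primitive eigenform attached to $E$ on the definite quaternion algebra determined by $M$. We need three known theorems.

\smallskip\noindent
(I) \emph{Reciprocity laws} (\cite{Lo}, \cite{Wg}; the form of Ihara's lemma assumed there is proved in \cite{MS}). There are elements $\vartheta_\cS\in\Lambda^-/r^m$ for $|\cS|$ even, with $\vartheta_\emptyset=\vartheta$, and classes $\kappa_\cS\in\Sel_\cS(M,E[r^m]\otimes\Lambda^-)$ for $|\cS|$ odd. If $|\cS|$ is odd and $\cS'$ differs from $\cS$ by one prime $\q$, then $\loc_\q\kappa_\cS$ is $\vartheta_{\cS'}$ times a generator of the local condition at $\q$. Let $J$ be the Jacobian of the Shimura curve of level $\n\prod_{\q\in\cS}\q$ and $\mathfrak m$ the maximal ideal of its Hecke algebra attached to $W$. Then $T_rJ/\mathfrak m\simeq W$, and the image of $\kappa_\cS$ in $H^1(M,W)$ is a unit multiple of the Kummer class of the Heegner point of conductor $1$.

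\smallskip\noindent
(II) \emph{Vanishing of the $\mu$-invariant} (\cite{Hu}, after Vatsal and Cornut--Vatsal). The element $\vartheta$ is not divisible by $r$.

\smallskip\noindent
(III) \emph{Wan's divisibility} (\cite[Theorems 3 and 82]{Wan}; see \cite[\S\S2--3]{BCS} for the hypotheses and the specialization to weight $2$). Over the compositum of the cyclotomic and anticyclotomic extensions of $M$, the $r$-adic $L$-function of $E$ is integral and divides the characteristic ideal of the dual Selmer group. (The curve $E$ is itself the minimal lift required there, and $W$ is reducible at all primes dividing $\n$.)

\begin{proposition}\label{converse}
Let $\cS$ be a finite set of $1$-admissible primes.
\begin{enumerate}
\item $\dim\Sel_\cS(M,W)\equiv|\cS|\pmod2$.
\item Let $g$ be a newform of parallel weight $2$, trivial character and level $\n\prod_{\q\in\cS}\q$, with residual representation $W$. If $\dim\Sel_\cS(M,W)=1$ then $L(g/M,s)$ has a simple zero at $s=1$.
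\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a lower bound.} By their interpolation formulas, the image in $\Lambda^-$ of the function in (III) is a constant times a unit times $\vartheta^2$. By (II) the constant is integral. Choose $\psi:\Gamma\to1+r\Z_r$ with $\psi(\vartheta)\neq0$. The Fitting ideal is contained in the characteristic ideal and commutes with specialization, and our local assumptions make control exact. Hence
\begin{equation}\label{lower}
\operatorname{length}\Sel_\emptyset(M,E[r^\infty]\otimes\psi)\geq2\ord_r\psi(\vartheta).
\end{equation}
Fix $m>\ord_r\psi(\vartheta)$. For a set $\mathcal U$ of $m$-admissible primes put $X_{\mathcal U}:=\Sel_{\mathcal U}(M,E[r^m]\otimes\psi)$. If $|\mathcal U|$ is even, put $t_{\mathcal U}:=\ord_r\psi(\vartheta_{\mathcal U})$.

\emph{Step 2: structure of $X_{\mathcal U}$.} Choose a set $Q$ of further $m$-admissible primes such that $X_{\mathcal U}[r]$ maps isomorphically to $\bigoplus_QH^1_{\rm f}[r]$. By global duality $X_{\mathcal U\cup Q}=0$, and the Selmer group relaxed at $Q$ is the graph of a skew-symmetric map $\bigoplus_QH^1_{\rm f}\to\bigoplus_QH^1_{\rm s}$. The kernel of this map is $X_{\mathcal U}$. So if $\dim X_{\mathcal U}[r]$ is odd then $X_{\mathcal U}$ has an element of order $r^m$.

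\emph{Step 3: a unit theta element.} Suppose that $|\mathcal U|$ is even, $t:=t_{\mathcal U}<m$, and $X_{\mathcal U}$ has length $l$ and exponent $r^e>1$. Choose $\q$ with $\loc_\q$ injective on a cyclic subgroup of order $r^e$, and let $X_0$ be the kernel of $\loc_\q$ on $X_{\mathcal U}$. The group relaxed at $\q$ has Lagrangian image, which must be $r^{m-e}H^1_{\rm f}\oplus r^eH^1_{\rm s}$. We get an exact sequence
\[ 0\longrightarrow X_0\longrightarrow X_{\mathcal U\cup\{\q\}}\longrightarrow r^eH^1_{\rm s}\longrightarrow0. \]
By (I) we have $e\leq t$. Step 2 then shows that $\dim X_{\mathcal U}[r]$ is even. For $\mathcal U=\emptyset$ this proves (1).

By Step 2 again, $X_{\mathcal U\cup\{\q\}}$ has an element $z$ of order $r^m$. As $r^e$ kills $X_0$, the image of $z$ generates $r^eH^1_{\rm s}$. So $\psi(\kappa_{\mathcal U\cup\{\q\}})$ is congruent modulo $X_0$ to a unit times $r^{t-e}z$, and it has order $r^{m-t+e}$. Choose $\q'$ with $\loc_{\q'}$ injective on the subgroup that it generates, and put $\mathcal U':=\mathcal U\cup\{\q,\q'\}$. Then $t_{\mathcal U'}=t-e$. Moreover, $X_{\mathcal U'}$ contains the kernel of $\loc_{\q'}$ on $X_{\mathcal U\cup\{\q\}}$, which has length at least $l-2e$.

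Thus $t$ decreases and $2t-l$ does not increase. For $\mathcal U=\emptyset$ the inequality $e\leq t<m$ shows that $X_\emptyset$ is the whole group in \eqref{lower}, so $2t-l\leq0$. After finitely many steps we reach a set $\mathcal U$ with $X_{\mathcal U}=0$ and $t_{\mathcal U}=0$.

\emph{Step 4: propagation.} Now work with $1$-admissible primes, modulo the maximal ideal of $\Lambda^-$. Let $\mathcal U\neq\mathcal V$ be sets with trivial Selmer groups, and suppose that $\vartheta_{\mathcal U}\neq0$. Change $\mathcal U$ at a prime where it differs from $\mathcal V$. The new Selmer group is a line, and by (I) it is spanned by $\kappa$. This class does not lie in $\Sel_{\mathcal V}$, so it is non-zero at a second prime where the two sets differ. Changing that prime as well gives a set closer to $\mathcal V$, with trivial Selmer group and non-zero theta element. By induction $\vartheta_{\mathcal V}\neq0$.

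In (2), apply this to $\mathcal V=\cS\cup\{\q\}$ for a suitable $\q$. We get $\kappa_\cS\neq0$. Since $T_rJ/\mathfrak m$ is irreducible, it is a quotient of the Tate module of the optimal quotient $A_g$ of $J$. As $W^{G_M}=0$, the Heegner point in $A_g(M)$ has infinite order. Now apply \cite[Theorem 1.2]{YZZ}.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

Put $\Delta:=\Gal(H/K)$ and $F:=H^\tau$, and let $\varepsilon_K$ be the character of $K$. Since $\chi$ is tame at $\ell$, we have $n|\ell+1$.

\emph{Step 1: a residual representation.} Choose a semistable elliptic curve $E/\Q$ such that
\begin{itemize}
\item $E$ is split multiplicative at $p$ and has good reduction at the primes dividing $6r\operatorname{disc}(H)$;
\item $a_\ell=0$, $a_r=2$, and $a_v^2\not\equiv(v+1)^2\pmod r$ for the primes $v\neq\ell$ ramified in $H/K$;
\item $W:=E[r]$ is irreducible and is ramified at every bad prime.
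\end{itemize}
To find $E$, prescribe the Weierstrass coefficients at finitely many primes. One may take $a_v\in\{0,1\}$, and one more prime forces irreducibility. Then vary the constant coefficient in a progression on which the discriminant is prime to $c_4$. The discriminant is quadratic in this coefficient, and an elementary sieve makes it free of seventh powers.

The image of Galois on $W$ is $\mathrm{GL}_2(\F_r)$, and it remains so over any solvable extension unramified at $r$. Since $2^4\not\equiv1\pmod r$, both $E$ and its twist by $\varepsilon_K$ satisfy over $F$ the first two assumptions of \S\ref{conv}. Put $W^+:=W$ and $W^-:=W\otimes\varepsilon_K$. Selmer groups over subfields of $H$ are defined by the same local conditions as before.

\emph{Step 2: the Selmer group over $H$.} Consider primes $q$ inert in $K$ whose Frobenius has eigenvalues $1,2$ on one of $W^\pm$. The other twist then has no local cohomology at $q$. Adding such primes, we can make both Selmer groups over $\Q$ vanish.

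For each sign, the group relaxed at $\ell$ is now spanned by one class $c$, because $\dim H^1(\Q_\ell,W^\pm)=2$. Add one more prime at which $c$ is non-zero. The Selmer group becomes a line, and global reciprocity against $c$ shows that it injects into $H^1(\Q_\ell,W^\pm)$. Let $\cS_1$ be the resulting set of primes. Then $\Sel_{\cS_1}(K,W)$ is a plane that injects at $\ell$. By duality it does not grow when the condition at $\ell$ is relaxed.

Let $X:=\Sel_{\cS_1}(H,W)$ and let $\mathfrak l$ be the prime of $H$ above $\ell$. A class in $X^\Delta$ descends to $K$ and satisfies there all the local conditions away from $\ell$. Indeed, $H^1(K_v,W)=0$ at the other ramified primes, $r$ is not anomalous, and the primes of $\cS_1$ split in $H/K$. Hence $X^\Delta=\Sel_{\cS_1}(K,W)$. The kernel of the $\Delta$-equivariant map
\begin{equation}\label{locl}
X\longrightarrow H^1_{\rm f}(H_{\mathfrak l},W)\simeq W
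\end{equation}
thus has no non-zero fixed vector. It is zero because $\Delta$ is an $r$-group. Therefore \eqref{locl} is an isomorphism and both groups $\Sel_{\cS_1}(F,W^\pm)$ are lines.

\emph{Step 3: the Selmer group over a CM field.} Choose $M/F$ as in \S\ref{conv} for both curves, with one prime above $p$ as the only inert bad prime and with all primes above $\cS_1$ inert. We also require $M$ to ramify at exactly one prime above some rational prime that splits completely in $H$. Then the $\Delta$-conjugates of $\varepsilon_M|_{G_H}$ are independent, so $W':=\Ind_H^K(W\otimes\varepsilon_M)$ is absolutely irreducible. Moreover, there is $\gamma\in G_K$ which generates $\Delta$, has eigenvalues $-1,-2$ on $W$ and satisfies $\varepsilon_M(\gamma^n)=-1$. It fixes a line in $W'$.

Non-zero classes $c^\pm\in H^1(F,W^\pm\otimes\varepsilon_M)$ give linearly independent classes in $H^1(K,W')$. The image of Galois contains non-trivial scalars. Hence these classes map the subgroup of $G_K$ acting trivially on $H$, $W$ and $W'$ onto $W'\oplus W'$. So we can alter $\gamma$ by an element of this subgroup to make both classes non-zero on $\gamma$.

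Take a prime of $K$ of degree one with Frobenius $\gamma$, and let $q$ be the rational prime below it. Then $q$ is inert in $F$ and $1$-admissible, the classes $c^\pm$ are non-zero at $q$, and $H^1(F_q,W^\pm)=0$. Adding such a prime leaves $\Sel(F,W^\pm)$ unchanged. It lowers the dimension of $\Sel(F,W^\pm\otimes\varepsilon_M)$ by one if this is positive, and raises it to one otherwise. The two dimensions have the same parity by Proposition \ref{converse}(1), so repeating this makes both zero. We obtain $\cS\supset\cS_1$ with
\[ \dim\Sel_\cS(M,W^+)=\dim\Sel_\cS(M,W^-)=1. \]

\emph{Step 4: the newform.} Fix an embedding $\bar\Q\hookrightarrow\bar\Q_r$. Frobenius at $\ell$ has eigenvalues $\pm1$ on $W$. So $W|_{G_{\Q_\ell}}$ has a lift on which inertia acts by $\chi\oplus\chi^{-1}$. At the primes of $\cS$ it has Steinberg lifts. By the theorem of Diamond and Taylor on lifts with prescribed inertial types (\cite{DT}), $W$ comes from a newform $f$ of weight $2$, trivial character and level $N_E\ell^2\prod_{q\in\cS}q$ having these types. It satisfies $a_p(f)=1$. We get infinitely many $f$, since $\cS$ can avoid any given finite set.

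The base change of $f$ to $F$ is unramified above $\ell$. Proposition \ref{converse}(2) applies to it and to its twist by $\varepsilon_K$. Therefore
\[ \sum_{j\bmod n}\ord_{s=1}L(f/K,\chi^j,s)=\ord_{s=1}L(f/H,s)\leq2. \]
Away from $\ell$, the Tunnell--Saito signs of $(f,\chi^j)$ do not depend on $j$. At $\ell$, the Jacquet--Langlands transfer of the local component of $f$ is two-dimensional and restricts to $\chi_\ell\oplus\chi_\ell^{-1}$ on $K_\ell^\times$. So the sign at $\ell$ is $-1$ exactly when $j\equiv\pm1$. Either these two factors have global sign $-1$, or the other $n-2>2$ factors do. The inequality excludes the second case, and \eqref{hyp} follows.

\emph{Step 5: the Galois action.} Let $\mathfrak r$ be the chosen prime of $\F$ above $r$ and $\mathbb T$ the $\mathfrak r$-adic Tate module of $A$. By Theorem \ref{A}(1), $\mathbb M:=A(H)\otimes_{\cO_\F}\cO_{\F,\mathfrak r}$ is free of rank $2$, and $\Delta$ acts on it with character $\chi^j+\chi^{-j}$ for some $j$. The Kummer map embeds $\mathbb M/\mathfrak r$ in $X\otimes\cO_\F/\mathfrak r$; the local conditions are checked as in \cite[\S5]{Zh}.

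Over $H_{\mathfrak l}$ the module $\mathbb T$ is unramified and Frobenius acts on it by $-\ell$. So we have a $\Delta$-equivariant map
\[ \mathbb M\longrightarrow H^1_{\rm f}(H_{\mathfrak l},\mathbb T)=\mathbb T/(\ell+1)\mathbb T, \]
where $\Delta$ acts on the target through inertia. It is onto, by \eqref{locl}. Hence $\mathbb M/r\simeq\mathbb T/r$. Comparing traces, we get $\zeta^j+\zeta^{-j}\equiv\zeta+\zeta^{-1}\pmod r$ for a primitive $n$-th root of unity $\zeta$. The difference of the two sides is $\zeta^{-j}(\zeta^{j+1}-1)(\zeta^{j-1}-1)$. Unless it vanishes, its valuation is at most $2/(r-1)<1$. So $j\equiv\pm1$, and Theorem \ref{A}(3) completes the proof. \qed

\subsection{Proof of Corollary \ref{C}}

It suffices to treat the field cut out by a character $\chi_0$ of $\Gal(H_0/K)$ of order $n=r^e$. Let $\mathcal E\subset K^\times/K^{\times n}$ be the finite group of classes whose divisors are divisible by $n$. The field $K(\boldsymbol\mu_n,\mathcal E^{1/n})$ is Galois over $\Q$ and has odd degree over $K(\boldsymbol\mu_n)$. So it has an involution that is non-trivial on $K$ and inverts $\boldsymbol\mu_n$.

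Let $\ell$ be a prime unramified in $H_0$ with this Frobenius. Then $\ell$ is inert in $K$, $n|\ell+1$, and the elements of $\mathcal E$ are $n$-th powers at $\ell$. By class field theory there is a character $\chi_1$ of $G_K$ of order $n$ that is totally ramified at $\ell$ and unramified elsewhere. The ring class characters $\chi':=\chi_1/\chi_1^\tau$ and $\chi_0\chi'$ have order $n$ and are totally ramified at $\ell$. Theorem \ref{B} applies to both, and the compositum of their fields contains the field of $\chi_0$. \qed

\begin{thebibliography}{GMM}
\bibitem[BDJ]{BDJ} D. Barrera, M. Dimitrov, A. Jorza, $p$-adic $L$-functions of Hilbert cusp forms and the trivial zero conjecture, J. Eur. Math. Soc. 24 (2022).
\bibitem[BG]{BG} F. Bergunde, L. Gehrmann, Leading terms of anticyclotomic Stickelberger elements and $p$-adic periods, Trans. AMS 370 (2018).
\bibitem[BD1]{BD1} M. Bertolini, H. Darmon, Heegner points, $p$-adic $L$-functions, and the Cerednik--Drinfeld uniformization, Invent. Math. 131 (1998).
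\bibitem[BD2]{BD2} M. Bertolini, H. Darmon, Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions, Ann. of Math. 162 (2005).
\bibitem[BD3]{BD3} M. Bertolini, H. Darmon, Hida families and rational points on elliptic curves, Invent. Math. 168 (2007).
\bibitem[BD4]{BD4} M. Bertolini, H. Darmon, The rationality of Stark--Heegner points over genus fields of real quadratic fields, Ann. of Math. 170 (2009).
\bibitem[B+]{Ast} M. Bertolini, H. Darmon, V. Rotger, M. A. Seveso, R. Venerucci, Heegner points, Stark--Heegner points, and diagonal classes, Ast\'erisque 434 (2022).
\bibitem[BCK]{BCK} A. Burungale, F. Castella, C.-H. Kim, A proof of Perrin-Riou's Heegner point main conjecture, Algebra Number Theory 15 (2021).
\bibitem[BCS]{BCS} A. Burungale, F. Castella, C. Skinner, Base change and Iwasawa main conjectures for $\mathrm{GL}_2$, arXiv:2405.00270.
\bibitem[BSW]{BSW} A. Burungale, C. Skinner, X. Wan, A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety, arXiv:2603.20886.
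\bibitem[Dar]{Dar} H. Darmon, Integration on $\mathcal H_p\times\mathcal H$ and arithmetic applications, Ann. of Math. 154 (2001).
\bibitem[Das]{Das} S. Dasgupta, Stark--Heegner points on modular Jacobians, Ann. Sci. ENS 38 (2005).
\bibitem[DT]{DT} F. Diamond, R. Taylor, Lifting modular mod $l$ representations, Duke Math. J. 74 (1994).
\bibitem[FH]{FH} S. Friedberg, J. Hoffstein, Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$, Ann. of Math. 142 (1995).
\bibitem[FP]{FP} C. Fuchs, D. H. Pham, The $p$-adic analytic subgroup theorem revisited, $p$-Adic Numbers Ultrametric Anal. Appl. 7 (2015).
\bibitem[Gr]{Gr} M. Greenberg, Stark--Heegner points and the cohomology of quaternionic Shimura varieties, Duke Math. J. 147 (2009).
\bibitem[GS]{GS} R. Greenberg, G. Stevens, $p$-adic $L$-functions and $p$-adic periods of modular forms, Invent. Math. 111 (1993).
\bibitem[GMM]{GMM} X. Guitart, M. Masdeu, S. Molina, An automorphic approach to Darmon points, Indiana Univ. Math. J. 69 (2020).
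\bibitem[Gu]{Guo} J. Guo, On the positivity of the central critical values of automorphic $L$-functions for $\mathrm{GL}(2)$, Duke Math. J. 83 (1996).
\bibitem[Hi]{Hi} H. Hida, On nearly ordinary Hecke algebras for $\mathrm{GL}(2)$ over totally real fields, Adv. Stud. Pure Math. 17 (1989).
\bibitem[Ho]{Ho} B. Howard, Bipartite Euler systems, J. Reine Angew. Math. 597 (2006).
\bibitem[Hu]{Hu} P.-C. Hung, On the non-vanishing mod $\ell$ of central $L$-values with anticyclotomic twists for Hilbert modular forms, J. Number Theory 173 (2017).
\bibitem[KT]{KT} C. Khare, J. Thorne, Potential automorphy and the Leopoldt conjecture, Amer. J. Math. 139 (2017).
\bibitem[Lo]{Lo} M. Longo, Anticyclotomic Iwasawa's main conjecture for Hilbert modular forms, Comment. Math. Helv. 87 (2012).
\bibitem[LMH]{LMH} M. Longo, K. Martin, Y. Hu, Rationality of Darmon points over genus fields of non-maximal orders, arXiv:1801.05779.
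\bibitem[LRV]{LRV} M. Longo, V. Rotger, S. Vigni, Special values of $L$-functions and the arithmetic of Darmon points, J. Reine Angew. Math. 684 (2013).
\bibitem[LV]{LV} M. Longo, S. Vigni, The rationality of quaternionic Darmon points over genus fields of real quadratic fields, arXiv:1105.3721.
\bibitem[MS]{MS} J. Manning, J. Shotton, Ihara's lemma for Shimura curves over totally real fields via patching, Math. Ann. 379 (2021).
\bibitem[MT]{MT} B. Mazur, J. Tate, Refined conjectures of the ``Birch and Swinnerton-Dyer type'', Duke Math. J. 54 (1987).
\bibitem[Mo1]{Mo1} C. P. Mok, Heegner points and $p$-adic $L$-functions for elliptic curves over certain totally real fields, Comment. Math. Helv. 86 (2011).
\bibitem[Mo2]{Mo2} C. P. Mok, On a theorem of Bertolini--Darmon about rationality of Stark--Heegner points over genus fields of real quadratic fields, arXiv:1801.09285.
\bibitem[Ne]{Ne} J. Nekov\'a\v r, The Euler system method for CM points on Shimura curves, in: $L$-functions and Galois representations, Cambridge Univ. Press, 2007.
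\bibitem[Ri]{Ri} K. Ribet, Twists of modular forms and endomorphisms of abelian varieties, Math. Ann. 253 (1980).
\bibitem[Sp]{Sp} M. Spie\ss, On special zeros of $p$-adic $L$-functions of Hilbert modular forms, Invent. Math. 196 (2014).
\bibitem[Sw]{Sw} N. Sweeting, Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory, arXiv:2012.11771.
\bibitem[Wan]{Wan} X. Wan, The Iwasawa main conjecture for Hilbert modular forms, Forum Math. Sigma 3 (2015).
\bibitem[Wg]{Wg} H. Wang, On the anticyclotomic Iwasawa main conjecture for Hilbert modular forms of parallel weights, Ann. Math. Qu\'ebec 47 (2023); arXiv:1909.12374.
\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang, W. Zhang, The Gross--Zagier formula on Shimura curves, Ann. of Math. Studies 184, 2013.
\bibitem[Zh]{Zh} W. Zhang, Selmer groups and the indivisibility of Heegner points, Camb. J. Math. 2 (2014).
\end{thebibliography}

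\end{document}
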